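\documentclass[11pt]{article}
\usepackage[width=16cm,top=3cm,bottom=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\del}{\partial}
\newcommand{\dbar}{\bar\partial}
\newcommand{\GK}{\mathcal{GK}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\IP}[1]{\langle #1\rangle}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Abelian Poisson structures and the\\ global generalized K\"ahler potential}
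\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A generalized K\"ahler metric is determined locally by its holomorphic data and one real function. Globally, it is not known in general whether the metrics with given holomorphic data even form a connected space. We solve the global problem, in every dimension, for structures of symplectic type on a compact K\"ahler manifold $X$ whose Poisson tensor is built from commuting holomorphic vector fields with zeros. This includes all toric Poisson manifolds. No symmetry is imposed on the metric, and the Poisson tensor need not be small. We show that the space of all such structures is homeomorphic to the product of the K\"ahler cone with $C^\infty(X,\R)/\R$. For these Poisson tensors, this proves the contractibility conjecture of Apostolov, Fu, Streets and Ustinovskiy and a global $\del\dbar$-lemma, and shows that every structure is a deformation of a K\"ahler metric. The proof extends the Aubin--Yau theorem to a Monge--Amp\`ere equation for Lagrangian bisections.
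\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

Generalized K\"ahler geometry was found by Gates, Hull and Ro\v{c}ek \cite{GHR} as the target geometry of sigma models with $N=(2,2)$ supersymmetry, and it was expected from the start that the metric should be governed by a single function. \'Alvarez, Gualtieri and Jiang \cite{AGJ}, extending the treatment of symplectic type in \cite{BGZ}, explained why this is so locally. The holomorphic data determine a symplectic manifold, the metric is a Lagrangian bisection of it, and the potential is a local generating function.

In K\"ahler geometry much more is true. By the $\del\dbar$-lemma the potential is global, and the metrics in a class form a convex set. This is the basis of the theory of canonical metrics. Lagrangian bisections, however, cannot be averaged, and two distant ones need not lie in a common Weinstein chart. It has therefore been doubted that a global potential exists \cite{AFSU,ASU}. Apostolov, Fu, Streets and Ustinovskiy conjectured that each class of structures under canonical deformation is nevertheless contractible \cite[Conjecture 1.4]{AFSU}. As Streets points out in \cite{S}, even connectedness is unknown in general once the Poisson tensor and the cohomology class are fixed.

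The available global results rest on special circumstances. When the two complex structures commute, the problem is linear \cite{AFSU}. On Calabi--Yau manifolds \cite{AFSU,S} and Bismut-flat manifolds \cite{GJS}, the generalized K\"ahler--Ricci flow converges to a fixed point. On toric manifolds, the \emph{torus-invariant} structures are described by convex functions \cite{Bou,W,ASU}. In this paper we construct a global potential for a class of Poisson manifolds on which we assume neither a canonical metric nor any invariance of the structure.

\subsection{Summary of the main Theorem}

Let $X=(M,I_+)$ be a connected compact K\"ahler manifold of complex dimension $n\geq2$, with K\"ahler cone $\cK$. A generalized K\"ahler structure of symplectic type on $X$ is a symplectic form $F$ taming $I_+$ such that the $(2,0)$-part $\sigma$ of its Poisson bracket is holomorphic. Up to normalization, $\sigma$ is Hitchin's Poisson structure \cite{H}. We write $\GK(X,\sigma)$ for the space of all such $F$ with given $\sigma$, in the $C^\infty$ topology. We call $\sigma$ \emph{abelian} if
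\begin{equation}\label{abelian}
\sigma=\tfrac12c^{ab}Z_a\wedge Z_b,
\end{equation}
where $c$ is a constant skew-symmetric complex matrix and $Z_1,\dots,Z_r$ are commuting holomorphic vector fields, each having a zero. Examples are the invariant Poisson structures on toric manifolds, the R-matrix structures defined by a maximal torus on flag manifolds, and the constant Poisson structures on projective equivariant compactifications of $\C^n$.

We show that the class $\kappa$ of any $F\in\GK(X,\sigma)$ is K\"ahler, and that $F$ is an exact Lagrangian section of a deformed cotangent bundle. It therefore carries an action function $\varphi$, defined up to a constant. The $(1,1)$-part of the Poisson bracket of $F$ is the inverse of a Hermitian metric $h$. Let $\omega_\kappa$ be a reference K\"ahler form in the class $\kappa$. Our main result, Theorem~\ref{main}, states that for abelian $\sigma$ the map
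\begin{equation}\label{map}
\GK(X,\sigma)\longrightarrow\cK\times C^\infty(X,\R)/\R,\qquad
F\longmapsto\Big([F],\ \log\frac{\det h}{\det\omega_\kappa}-\varphi\Big)
\end{equation}
\emph{is a homeomorphism}. Its second component is the global potential. It determines the metric within its class and is subject to no constraint. For $\sigma=0$ this is the theorem of Aubin and Yau \cite{Au,Y}.

\subsection{Consequences of the main Theorem}

It follows that $\GK(X,\sigma)$ is contractible, as is its part in each K\"ahler class. This proves the conjecture of \cite{AFSU} for these structures. Any two cohomologous structures are joined by a Hamiltonian deformation, which is the generalized K\"ahler form of the $\del\dbar$-lemma. Goto \cite{Go} and Gualtieri \cite{Gu2} deform a K\"ahler metric into structures with Poisson tensor $t\sigma$ for small $t$. We obtain a global converse: every element of $\GK(X,\sigma)$ lies in such a family, defined for all $t\in\R$. These statements are collected in Corollary~\ref{cor}.

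We do not settle the general problem. Non-abelian Poisson tensors and structures not of symplectic type are not treated here. Nor is the Calabi equation, in which $\varphi$ is omitted from \eqref{map}. Remark~\ref{limits} indicates where our hypotheses are used.

\subsection{Outline of the paper}

In Section~\ref{s1} we describe structures of symplectic type through their Poisson bracket. In Section~\ref{s2} we show that every structure with abelian Poisson tensor has a moment map, and use this to place it in the deformed cotangent bundle of Xu \cite{Xu} and Bischoff--Gualtieri \cite{BG}. In Section~\ref{s3} we prove the a priori estimates. The main point is that the moment map satisfies a scalar equation, and that its square absorbs the terms for which the K\"ahler argument fails. In Section~\ref{s4} we prove the main theorem by scaling $\sigma$ to zero.

\section{Generalized K\"ahler structures and the Poisson bracket}\label{s1}

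In this section we set up the calculus used throughout the paper. The Poisson tensor is arbitrary here. Types, and the operators $\del,\dbar$, refer to $I_+$ unless they carry a subscript. Repeated indices are summed.

\subsection{Structures of symplectic type}

Let $F$ be a symplectic form taming $I_+$, and define $I_-$ by $F(I_-w,w')=-F(w,I_+w')$. Then $F$ tames $I_-$ as well, with the same quadratic form $g(w,w)=F(w,I_\pm w)$. If $I_-$ is integrable, then $(g,I_+,I_-)$ is a generalized K\"ahler structure, said to be of \emph{symplectic type} \cite{EFG,ASU}.

For a complex 1-form $\gamma$, define $H_\gamma$ by $\iota_{H_\gamma}F=-i\gamma$. Put $H_u=H_{du}$ and $\{u,v\}=H_uv$. This is an imaginary multiple of the usual Poisson bracket, and
\begin{equation}\label{rules}
\overline{H_\gamma}=-H_{\bar\gamma},\qquad \gamma(H_{\gamma'})=-\gamma'(H_\gamma),\qquad [H_u,H_v]=H_{\{u,v\}}.
\end{equation}
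Under a variation $\dot F$ of $F$, the bracket $\{u,v\}$ varies by $i\dot F(H_u,H_v)$.

In holomorphic coordinates on $X$, set
\[
\sigma^{pl}=\{z^p,z^l\},\qquad k^{p\bar q}=\{z^p,\bar z^q\},\qquad D^p=H_{z^p}=\sigma^{pl}\del_l+k^{p\bar m}\del_{\bar m},
\]
and let $\bar D^q=-H_{\bar z^q}$ be the conjugate of $D^q$. The $D^p$ form a frame of $T^{0,1}_-$, and $[D^p,D^l]=H_{\sigma^{pl}}$. Hence $I_-$ is integrable exactly when $\sigma=\frac12\sigma^{pl}\del_p\wedge\del_l$ is holomorphic, which we assume from now on.

If $\iota_wF=\xi+\bar\xi$ with $\xi$ of type $(1,0)$, then $g(w,w)=2k^{p\bar q}\xi_p\bar\xi_q$. So taming is equivalent to positivity of the Hermitian matrix $k$. Its inverse $h_{p\bar q}$ is a Hermitian metric on $T^{1,0}X$, which we denote by $\IP{\cdot,\cdot}$ and $|\cdot|$. For a function $u$ we write $Du=(D^pu)\del_p$, so that $H_u=-Du+\overline{D\bar u}$. For real vectors $w$, the Cauchy--Schwarz inequality gives
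\begin{equation}\label{cs}
g(w,w)\leq2|w^{1,0}|^2,\qquad |\dbar_-u(w)|^2\leq\tfrac12|Du|^2g(w,w).
\end{equation}

\subsection{The Laplacian}

Put $\Phi=\log\det h$ and
\[
g^{l\bar m}=k^{l\bar m}+h_{p\bar q}\sigma^{pl}\bar\sigma^{qm},\qquad \Delta=g^{l\bar m}\del_l\del_{\bar m}.
\]
Expanding both sides in coordinates, we find
\begin{equation}\label{symbol}
h_{p\bar q}\,D^pu\,\bar D^qv+\{u,v\}=g^{l\bar m}u_lv_{\bar m}.
\end{equation}
In particular $|du|^2:=g^{l\bar m}(u_l\bar u_{\bar m}+\bar u_lu_{\bar m})$ equals $|Du|^2+|D\bar u|^2$.

\begin{lemma}\label{lap}
The real operator $\cL u=h_{p\bar q}(\del_-\dbar_-u)(\bar D^q,D^p)$ satisfies
\[
\cL=h_{p\bar q}\bar D^qD^p+\Phi_pD^p,
\]
and differs from $\Delta$ by a real vector field.
\end{lemma}
\begin{proof}
We have $d\dbar_-u(\bar D^q,D^p)=\bar D^qD^pu-\dbar_-u([\bar D^q,D^p])$. By \eqref{rules},
\[
h_{p\bar q}[\bar D^q,D^p]=h_{p\bar q}H_{k^{p\bar q}}=-H_\Phi=-\Phi_pD^p+\Phi_{\bar q}\bar D^q.
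\]
This gives the formula, and \eqref{symbol} identifies the principal symbol.
\end{proof}

\section{Moment maps and Legendrian sections}\label{s2}

From now on $X$ is K\"ahler and $\sigma$ is abelian, so that $\sigma^{pl}=c^{ab}Z_a^pZ_b^l$. We show that all structures in a given cohomology class are Lagrangian sections of one explicit symplectic manifold. We do not assume that they can be connected to one another.

\subsection{Existence of moment maps}

The following lemma is a case of generalized K\"ahler Hodge theory \cite{Gu1} which admits a direct proof.

\begin{lemma}\label{moment}
For $F\in\GK(X,\sigma)$ there are complex functions $\mu_a$, unique up to constants, with $D\mu_a=Z_a$. They satisfy $\{\mu_a,\mu_b\}=0$.
\end{lemma}
\begin{proof}
The kernel of $D$ consists of the $I_-$-holomorphic functions, which are constant. Since $D$ has injective symbol, we may write $Z_a=D\mu_a+W$ with $W$ orthogonal to the image of $D$ in $L^2(h,F^n)$. Put $\gamma=h_{p\bar q}W^pd\bar z^q$, so that $\gamma(D^p)=W^p$. Orthogonality says that $\int\gamma(H_u)F^n=0$ for all $u$, that is, $d\gamma\wedge F^{n-1}=0$.

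The form $d\gamma$ vanishes on $T^{1,0}_+$ by type. It also vanishes on $T^{0,1}_-$, because
\[
d\gamma(D^p,D^l)=D^pZ_a^l-D^lZ_a^p-Z_a(\sigma^{pl})=-(L_{Z_a}\sigma)^{pl}=0.
\]
These two subbundles are complementary, so $d\gamma$ is a section of $(T^{0,1}_+)^*\wedge(T^{1,0}_-)^*$. Consider the Hermitian form $b(\xi,\xi')=\bar\xi'(H_\xi)$ on covectors. It is negative definite on $(T^{0,1}_+)^*$ and positive definite on $(T^{1,0}_-)^*$, and these two spaces are $b$-orthogonal. The induced form on their wedge product is therefore definite. For a primitive 2-form $\beta$, the form $\beta\wedge\bar\beta\wedge F^{n-2}$ is a universal nonzero multiple of $b(\beta,\beta)F^n$. By Stokes' theorem, $d\gamma=0$.

Thus $\bar\gamma$ is a closed holomorphic 1-form. The function $\bar\gamma(Z_a)$ is constant, and it vanishes since $Z_a$ has a zero. Hence
\[
\int|W|^2F^n=\int\bar\gamma(W)F^n=-\int\bar\gamma(D\mu_a)F^n=\int\bar\gamma(H_{\mu_a})F^n=0,
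\]
again by Stokes' theorem. So $W=0$.

Finally, the Jacobi identity gives $D\{\mu_a,\mu_b\}=[Z_b,Z_a]=0$. So $\{\mu_a,\mu_b\}$ is constant, and its integral against $F^n$ is zero.
\end{proof}

Choose K\"ahler forms $\omega=\omega_\kappa=i\omega_{l\bar m}dz^l\wedge d\bar z^m$ depending smoothly on $\kappa\in\cK$, using a partition of unity. Lemma~\ref{moment}, applied to $F=\omega$ and $c=0$, gives functions $\theta_a$ of mean zero with
\begin{equation}\label{theta}
\del_{\bar m}\theta_a=\omega_{l\bar m}Z_a^l,\qquad Z_a\theta_b=Z_b\theta_a,\qquad Z_a\bar\theta_b=\bar Z_b\theta_a.
\end{equation}

\subsection{The deformed cotangent bundle}

To a $(1,0)$-form $\alpha$ on $X$ we associate
\begin{equation}\label{data}
\mu_a=\theta_a+\alpha(Z_a),\qquad \lambda=\alpha+\tfrac12c^{ab}\mu_a\,d\mu_b,\qquad F_\alpha=\omega-i\,d\lambda.
\end{equation}

\begin{definition}
A \emph{Legendrian section} is a pair $(\alpha,\varphi)$, with $\varphi$ a real function, such that $d\varphi=\lambda+\bar\lambda$. The form $F_\alpha$ is then real, and the section is called \emph{positive} if $F_\alpha$ tames $I_+$.
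\end{definition}

We shall use one piece of linear algebra twice. Suppose that a nondegenerate complex 2-form $\Omega$ has a bracket for which $\{\mu_a,\mu_b\}=0$. Then $\Omega-\frac i2c^{ab}d\mu_a\wedge d\mu_b$ is nondegenerate, since it has the Hamiltonian vector fields $H_u-c^{ab}\{u,\mu_a\}H_{\mu_b}$. Its bracket is
\begin{equation}\label{twist}
\{u,v\}+c^{ab}\{u,\mu_a\}\{v,\mu_b\}.
\end{equation}

Let $\cZ$ be the total space of $(T^{1,0}X)^*$. Taking $\alpha$ in \eqref{data} to be the tautological form defines $\mu_a$, $\lambda$ and $\Omega=\omega-i\,d\lambda$ on $\cZ$. For $c=0$ this is Donaldson's twisted cotangent bundle \cite{D}. Indeed, if $\omega=i\del\dbar u_0$ locally and $\xi_l=\alpha_l+\del_lu_0$, then $\Omega=i\,dz^l\wedge d\xi_l$. The $\mu_a$ are holomorphic in the coordinates $(z,\xi)$, and $\{z^p,\mu_a\}=Z_a^p$.

If $\Omega$ pulls back to a nondegenerate form under a section, then the differential of the section is a symplectic isomorphism $T_\C M\to T^{1,0}\cZ$. So pullback preserves brackets of holomorphic functions. For $c=0$, the bracket $\{\mu_a,\mu_b\}$ is constant on the fibres because the $Z_a$ commute, and it vanishes on the zero section by Lemma~\ref{moment}. We may therefore apply \eqref{twist}. For every $c$, the form $\Omega$ is holomorphic symplectic, with
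\begin{equation}\label{brackets}
\{z^p,z^l\}=\sigma^{pl},\qquad\{z^p,\mu_a\}=Z_a^p,\qquad\{\mu_a,\mu_b\}=0.
\end{equation}
This is the R-matrix construction of Xu \cite{Xu}, which Bischoff and Gualtieri \cite{BG} used to describe the Morita bimodules of toric Poisson varieties. Since $d(\lambda+\bar\lambda)=-2\Im\Omega$, the form $d\varphi-\lambda-\bar\lambda$ is a contact form on $\cZ\times\R$. This explains our terminology.

\begin{proposition}\label{leg}
The class of every $F\in\GK(X,\sigma)$ is a K\"ahler class. The map $(\kappa,\alpha,\varphi)\mapsto F_\alpha$ is a homeomorphism from the space of positive Legendrian sections, modulo constants in $\varphi$, onto $\GK(X,\sigma)$. The functions $\mu_a$ in \eqref{data} are those of Lemma~\ref{moment}.
\end{proposition}
\begin{proof}
For a positive Legendrian section, the relations \eqref{brackets} pull back to $(M,F_\alpha)$. So $F_\alpha\in\GK(X,\sigma)$ and $D\mu_a=Z_a$.

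Conversely, given $F$, take $\mu_a$ from Lemma~\ref{moment} and put $G=F+\frac i2c^{ab}d\mu_a\wedge d\mu_b$. By \eqref{twist} with $-c$ in place of $c$, the bracket of $G$ satisfies $\{z^p,z^l\}=0$ and $\{z^p,\mu_a\}=Z_a^p$. Therefore
\[
G^{0,2}=0,\qquad(\iota_{Z_a}G)^{0,1}=i\dbar\mu_a.
\]
In particular the real class $\kappa=[F]=[G]$ has type $(1,1)$. For a K\"ahler form $\omega'$ and $s\geq0$, the form $F+s\omega'$ tames $I_+$. Hence $\int_Y(\kappa+s[\omega'])^{\dim Y}>0$ for every irreducible subvariety $Y$. By Demailly--P\u aun \cite[Theorem 4.2]{DP}, this implies that $\kappa$ is a K\"ahler class.

The form $G-\omega_\kappa$ is exact and has no $(0,2)$-part. By Hodge theory it equals $-i\,d\alpha$ for a $(1,0)$-form $\alpha$, unique up to a holomorphic 1-form. Contracting with $Z_a$ gives $\dbar\mu_a=\dbar(\theta_a+\alpha(Z_a))$. After adjusting the constants in $\mu_a$, we have $F=F_\alpha$. As $F$ is real, $\lambda+\bar\lambda$ is closed. Holomorphic 1-forms annihilate the $Z_a$, so adding one to $\alpha$ does not change $\mu_a$. Exactly one choice makes $\lambda+\bar\lambda$ exact. Thus $F$ determines $\alpha$ and $d\varphi$. Each step solves a linear elliptic problem with kernel of constant dimension, so the dependence on $F$ is continuous.
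\end{proof}

\subsection{The second complex structure}

Fix a positive Legendrian section. Put $\Lambda=H_\lambda$ and let $v$ be the $(1,0)$-part of $\Lambda$. From \eqref{rules} and \eqref{brackets} we obtain $v^p=-\lambda(D^p)$ and $\Lambda\mu_a=-\lambda(H_{\mu_a})$, that is,
\begin{equation}\label{liouville}
v=v^bZ_b,\quad v^b=c^{ab}(\tfrac12\mu_a-\theta_a),\qquad\qquad\Lambda\mu_a=\mu_a-\theta_a.
\end{equation}
Let $A(x,\zeta)=\exp(\zeta^bZ_b)x$ be the holomorphic action of $\C^r$ on $X$, and define
\[
y:M\to X,\qquad y(x)=A(x,\zeta(x)),\qquad\zeta^b=-c^{ab}\mu_a.
\]

\begin{proposition}\label{minus}
The map $y$ is a biholomorphism from $(M,I_-)$ to $X$, and
\begin{equation}\label{decomp}
F=y^*\omega+i\del_-\dbar_-\psi+d\eta
\end{equation}
for a real function $\psi$ and a real 1-form $\eta$. With a constant $C$ depending only on $\omega$, $c$, the $Z_a$ and $\sup|\mu|$, we have
\[
y^*\omega^n\leq C\omega^n,\quad |(dy)^{-1}|_\omega\leq C(1+|d\mu|_\omega)^{2n},\quad|\psi-\varphi|\leq C,\quad\eta(w)^2\leq C\,g(w,w)\sum_a|Z_a|^2.
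\]
\end{proposition}
\begin{proof}
Since the $Z_a$ commute, $dy=d_xA\circ(1+T)$, where $T=Z_b\otimes d\zeta^b+\bar Z_b\otimes d\bar\zeta^b$. The $(1,0)$-part of $(1+T)D^p$ is $\sigma^{pl}\del_l-c^{ab}Z_a^pZ_b=0$. So $y$ is $I_-$-holomorphic.

Let $(Y_j)$ be the list $(Z_a,\bar Z_a)$ and $(m_j)$ the list $(\mu_a,\bar\mu_a)$. Put $B_{jl}=Y_lm_j$ and $\mathsf c=\operatorname{diag}(c,\bar c)$, so that $\det(1+T)=\det(1+\mathsf cB)$. Evaluating $d(\lambda+\bar\lambda)=0$ on pairs of the commuting fields $Y_j$ and using \eqref{theta}, we find $B^\top-B+B^\top\mathsf cB=0$. Hence $(1-\mathsf cB^\top)(1+\mathsf cB)=1$. The two factors have equal determinants since $\mathsf c$ is skew, so $\det(1+T)=\pm1$. This proves the first two estimates. It also shows that $y$ is a covering map. Being homotopic to the identity, it is a diffeomorphism.

By \eqref{liouville}, the $I_-$-antilinear part of $\lambda$ is $-v^b\dbar_-\mu_b$. Since $\lambda+\bar\lambda=d\varphi$, it follows that
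\[
\lambda=\del_-\varphi-2i\Im(v^b\dbar_-\mu_b).
\]
On $X\times\C^r$, Cartan's formula along the flow of $\zeta^bZ_b$ gives
\[
A^*\omega=\omega-i\,d\del P,\qquad P(x,\zeta)=\int_0^12\Re\big(\zeta^b\theta_b(A(x,s\zeta))\big)\,ds.
\]
Pull this back by $j=(y,-\zeta)$, for which $A\circ j$ is the identity. As $y$ is holomorphic, $j^*\del P$ differs from $\del_-(P\circ j)$ by an imaginary combination of the forms $\dbar_-\mu_a$ and their conjugates, with bounded coefficients. Substituting into $F=\omega-i\,d\lambda$ yields \eqref{decomp} with $\psi=\varphi+P\circ j$. The bound on $\eta$ follows from \eqref{cs}.
\end{proof}

\section{The Monge--Amp\`ere equation}\label{s3}

In this section we estimate the positive Legendrian sections which satisfy
\begin{equation}\label{MA}
\det h=e^{\varphi+f}\det\omega
\end{equation}
for a given real function $f$. Locally $\Phi=\Psi+\varphi$, where $\Psi=f+\log\det\omega$ is known. We write $\dv Z=\del_pZ^p+\Psi_pZ^p$ and introduce the known global functions
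\[
\beta_a=\dv Z_a-\theta_a.
\]

\subsection{The differentiated equation}

The 1-form $\del\varphi-\lambda$ is imaginary, so $H_{\del\varphi-\lambda}$ is a real vector field. We work with the real elliptic operator
\begin{equation}\label{P}
\cP=\cL-H_{\del\varphi-\lambda}=h_{p\bar q}\bar D^qD^p+\Psi_pD^p+\Lambda.
\end{equation}
Applying it to $z^l$, we see that $\cP=\Delta+V+\bar V$, where
\[
V^l=\del_p\sigma^{pl}+\Psi_p\sigma^{pl}+v^l=\nu^bZ_b^l,\qquad\nu^b=c^{ab}(\tfrac12\mu_a+\beta_a).
\]
For a $(1,0)$ vector field $U$, regarded as a column in holomorphic coordinates, put
\begin{gather*}
\cQ U=\cP U-g^{l\bar m}(\del_lk)k^{-1}\del_{\bar m}U,\\
(NU)^p=\nu^bU^l\del_lZ_b^p,\qquad(\chi U)^p=k^{p\bar m}(\omega_{l\bar m}-\Psi_{l\bar m})U^l.
\end{gather*}
Traces of $k$ and of $g^{-1}=(g^{l\bar m})$ are taken with respect to $\omega$.

\begin{proposition}\label{identities}
We have
\begin{align}
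\cP\mu_a&=\mu_a+\beta_a,\label{Pmu}\\
\cP\varphi&=n-\tr k+\tr(g^{-1}-k)-2\Re\big(\IP{Z_b,D\bar v^b}+v^b\dv Z_b\big).\label{Pphi}
\end{align}
For any local function $u$, the vector field $U=Du$ satisfies
\begin{equation}\label{master}
\cQ U=NU+D\cP u+(U\nu^b)Z_b-U+\chi U-\tfrac12c^{ab}(\bar D^mu)(\del_{\bar m}\mu_a)Z_b.
\end{equation}
\end{proposition}
\begin{proof}
Equation \eqref{Pmu} follows from \eqref{P}, \eqref{liouville} and $D\mu_a=Z_a$. Since $L_\Lambda F=F-\omega$, differentiating $\iota_{D^p}F=-i\,dz^p$ along $\Lambda$ gives
\begin{equation}\label{comm}
[\Lambda,D^p]=H_{v^p}-D^p+\omega_{l\bar m}\big(k^{p\bar m}D^l+\sigma^{pl}\bar D^m\big).
\end{equation}

For \eqref{Pphi}, note that $H_\varphi=\Lambda-\bar\Lambda$. Thus $D^p\varphi=\bar\Lambda z^p-v^p$ and $\Lambda\varphi=\bar\Lambda\varphi$. The conjugate of \eqref{comm} gives
\[
h_{p\bar q}\bar D^q\bar\Lambda z^p=-\bar\Lambda\Phi-\overline{h_{p\bar q}\bar D^qv^p}+n-\tr k+\tr(g^{-1}-k).
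\]
Insert this into \eqref{P} and use $\Phi=\Psi+\varphi$. The terms containing $v$ add up to $-2\Re(h_{p\bar q}\bar D^qv^p+\Psi_pv^p)$, which is the last term of \eqref{Pphi}.

For \eqref{master}, let $\nabla$ be the Chern connection of $h$. The expression
\[
\cQ U-NU-(U\nu^b)Z_b=g^{l\bar m}\nabla_l\del_{\bar m}U+[V+\bar V,U]^{1,0}
\]
is independent of the coordinates, as are the remaining terms. By continuity it suffices to work on the dense open set where $\sigma$ has maximal rank, in Darboux coordinates with $\sigma^{pl}$ constant. There the $D^p$ commute, and so $D^pk^{l\bar m}=D^lk^{p\bar m}$. We commute $D^p$ with the three terms of \eqref{P}. For the first, \eqref{symbol} gives
\begin{align*}
[h_{j\bar q}\bar D^qD^j,D^p]u&=h_{j\bar m}\big(\{k^{p\bar m},U^j\}+h_{l\bar q}D^lk^{p\bar m}\,\bar D^qU^j\big)\\
&=g^{l\bar q}(\del_lk^{p\bar m})h_{j\bar m}\del_{\bar q}U^j.
\end{align*}
For the second,
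\[
[\Psi_lD^l,D^p]u=-k^{p\bar m}\Psi_{l\bar m}U^l+U^l\del_l(V^p-v^p).
\]
For the third, \eqref{comm} gives
\[
[\Lambda,D^p]u=U^l\del_lv^p-U^p+k^{p\bar m}\omega_{l\bar m}U^l+(\sigma^{pl}\omega_{l\bar m}-\del_{\bar m}v^p)\bar D^mu.
\]
By \eqref{theta} and \eqref{liouville}, $\sigma^{pl}\omega_{l\bar m}-\del_{\bar m}v^p=-\frac12c^{ab}(\del_{\bar m}\mu_a)Z_b^p$. Adding the three commutators proves \eqref{master}.
\end{proof}

The columns of $k$ are the fields $D\bar z^q$, and $\cP\bar z^q=\bar\nu^b\bar Z_b^q$. So \eqref{master} gives
\begin{equation}\label{Qk}
\cQ k=Nk+kN^*+Ek,
\end{equation}
where $E$ is the endomorphism
\begin{equation}\label{E}
EW=\IP{W,Z_b}D\bar\nu^b+(W\nu^b)Z_b-W+\chi W-\tfrac12c^{ab}\big(\bar\sigma^{mq}h_{j\bar q}W^j\del_{\bar m}\mu_a\big)Z_b.
\end{equation}
Equation \eqref{Qk} is of Hermitian--Yang--Mills type. This structure is known for pluriclosed flow \cite{GJS} and for the twisted Monge--Amp\`ere equation \cite{SW}. What matters here is the precise form of $E$.

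The Bochner formula for $\nabla$ reads
\[
\cP|U|^2=|\nabla U|^2+2\Re\IP{\cQ U,U}-\IP{(\cQ k)k^{-1}U,U},
\]
with $|\nabla U|^2=g^{l\bar m}(\IP{\nabla_lU,\nabla_mU}+\IP{\del_{\bar m}U,\del_{\bar l}U})$. By \eqref{Qk} it becomes
\begin{equation}\label{bochner}
\cP|U|^2=|\nabla U|^2+2\Re\IP{\cQ U-NU,U}-\IP{EU,U}.
\end{equation}

\subsection{An upper bound for the potential}

The function $\psi$ in \eqref{decomp} is not quasi-plurisubharmonic. The next lemma replaces the mean value inequality for it. It is a variant of the Gaussian estimate of Streets \cite[\S2.3]{S}, which we prove by restriction to complex lines.

\begin{lemma}\label{sup}
Suppose that $F=\omega+i\del\dbar\psi+d\eta$ tames $I_+$, and that
\[
\eta(w)^2\leq B\,F(w,I_+w),\qquad F(w,I_+w)\leq R\,\omega(w,I_+w),
\]
for constants $B$ and $R\geq2$. Then, with $C$ depending only on $(X,\omega)$,
\[
\sup\psi\leq\log\int_Xe^\psi\omega^n+C+C\sqrt{B\log R}.
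\]
\end{lemma}
\begin{proof}
Take a unit coordinate ball, from a fixed compact family, centred at a maximum point of $\psi$. On a complex line through the centre, let $a(\rho)$ be the integral of $F$ over the disc of radius $\rho$. Let $m(\rho)$ be the mean of $\psi$ over the boundary of this disc. Stokes' theorem and the Cauchy--Schwarz inequality give
\[
\pi\rho\,m'(\rho)\geq-C\rho^2-\Big|\oint\eta\Big|\geq-C\rho^2-\big(2\pi B\rho\,a'(\rho)\big)^{1/2}.
\]
We integrate this inequality, using $a'(\rho)\leq CR\rho$ for $\rho\leq R^{-1/2}$ and the Cauchy--Schwarz inequality for larger $\rho$. For all $\rho\leq1$ we obtain
\[
\sup\psi=m(0)\leq m(\rho)+C+C\sqrt B+C\sqrt{B\,a(1)\log R}.
\]
Now average over all lines and over $\rho\in[\frac12,1]$. By Jensen's inequality, the average of $m(\rho)$ is at most $\log\int e^\psi\omega^n+C$. Write $F=d\gamma$ on the closed ball. Then the average of $a(1)$ is a constant multiple of
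\[
\int_{|z|=1}\gamma\wedge(i\del\dbar|z|^2)^{n-1}=\int_{|z|<1}F\wedge(i\del\dbar|z|^2)^{n-1}\leq C\int_XF\wedge\omega^{n-1}=C\int_X\omega^n.\qedhere
\]
\end{proof}

\subsection{A priori estimates}

\begin{theorem}\label{estimates}
Let $c$ and $\kappa$ range over compact sets, and $f$ over a bounded subset of $C^\infty(X,\R)$. Then the positive Legendrian sections satisfying \eqref{MA} are bounded in $C^\infty$, and the metrics $h$ are uniformly equivalent to $\omega$.
\end{theorem}
\begin{proof}
We denote uniform constants by $C$ and $K$, and put
\[
\tau=\tr k,\qquad s=\sum_a|Z_a|^2,\qquad S=\sum_a|d\mu_a|^2=s+\sum_a|D\bar\mu_a|^2.
\]
Note that $0\leq\tr(g^{-1}-k)\leq Cs$. We bound $\mu$ and $s$ first, then bound $\tau$ and $S$ in terms of $\sup\varphi$, and finally close the estimates with Lemma~\ref{sup}.

\textbf{Step 1.} By \eqref{Pmu}, $\cP|\mu|^2=S+2|\mu|^2+2\Re(\bar\mu_a\beta_a)$. The maximum principle gives $|\mu|\leq\sup|\beta|$, and hence
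\begin{equation}\label{barrier}
|\mu|\leq C,\qquad\cP|\mu|^2\geq S-C.
\end{equation}
In particular $v^b$ and $\nu^b$ are bounded.

\textbf{Step 2.} Since the $Z_a$ are holomorphic and commute, $\cQ Z_a=NZ_a$. So \eqref{bochner} gives $\cP s=\sum|\nabla Z_a|^2-\sum\IP{EZ_a,Z_a}$. We estimate the last sum without using $\tau$. If $u$ is one of the known functions $\beta_a,\theta_a$, or the conjugate of one, then $|Z_eu|\leq C$ and
\begin{equation}\label{known}
|\IP{Du,Z_e}|=|\bar Z_eu+c^{ab}\IP{Z_a,Z_e}Z_bu|\leq C(1+s).
\end{equation}
The quantities $Z_e\mu_a$ and $\IP{D\bar\mu_a,Z_e}$ are at most $\sqrt{sS}\leq S$ in modulus. The term $\IP{\chi Z_e,Z_e}=(\omega_{l\bar m}-\Psi_{l\bar m})Z_e^l\bar Z_e^m$ is bounded. By the definition of $g^{l\bar m}$, the last parenthesis in \eqref{E} is at most $|W|\sqrt S$ in modulus. Altogether,
\[
|\IP{EZ_e,Z_e}|\leq C(1+s)(1+S).
\]
As the $Z_a$ are holomorphic, $g^{l\bar m}s_ls_{\bar m}\leq s\sum|\nabla Z_a|^2$. Therefore $\cP\log(1+s)\geq-C(1+S)$. For large $K$, \eqref{barrier} shows that $s\leq S\leq C$ at a maximum of $\log(1+s)+K|\mu|^2$. Hence $s\leq C$ everywhere.

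It now follows from \eqref{E}, \eqref{Pphi} and \eqref{known} that
\begin{equation}\label{errors}
\tr g^{-1}\leq\tau+C,\qquad\|E\|\leq C(1+\tau+\sqrt S),\qquad|\cP\varphi+\tau|\leq C(1+\sqrt S),
\end{equation}
where $\|E\|$ is the operator norm for $h$. Also, the matrix of brackets in an $h$-unitary coframe is bounded, since $|\sigma|\leq Cs$. So $F^n$ is at least a uniform multiple of the volume form of $h$. By \eqref{MA},
\begin{equation}\label{volume}
\int e^\varphi\omega^n\leq C\int F^n\leq C.
\end{equation}

\textbf{Step 3.} By \eqref{barrier} and \eqref{errors}, $\cP(|\mu|^2-\varphi)\geq\tau-C$. At a maximum of $|\mu|^2-\varphi$ we thus have $e^{-\varphi-f}\leq(\tau/n)^n\leq C$. Hence $\varphi\geq-C$ everywhere.

Next, take the trace of \eqref{Qk} at the centre of normal coordinates for $\omega$. The matrix $N$ is bounded in these coordinates, and the curvature of $\omega$ contributes at most $C\tau\tr g^{-1}$. So
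\[
\cP\tau\geq g^{l\bar m}\tr\big((\del_lk)k^{-1}\del_{\bar m}k\big)-C(1+\tau+\sqrt S)\tau.
\]
By the Cauchy--Schwarz inequality, the first term is at least $\tau^{-1}g^{l\bar m}\tau_l\tau_{\bar m}$. Thus $\cP\log\tau\geq-C(1+\tau+\sqrt S)$. For large $K$ we obtain
\[
\cP\big(\log\tau-K\varphi+|\mu|^2\big)\geq\tau+S-C\sqrt S-C\geq\tau-C.
\]
The maximum principle and the lower bound on $\varphi$ give
\begin{equation}\label{tau}
\tau\leq Ce^{K\varphi},\qquad\tr_\omega h\leq Ce^\varphi\tau^{n-1},
\end{equation}
the second inequality being a consequence of \eqref{MA}.

\textbf{Step 4.} Apply \eqref{master} with $u=\mu_a$ and $u=\bar\mu_a$. By \eqref{Pmu} and Step 2,
\[
|\cQ U-NU|\leq C(1+\tau+\sqrt S)\sqrt{1+S}.
\]
Summing \eqref{bochner} over these $U$, we get $\cP S\geq\sum|\nabla U|^2-C(1+\tau+\sqrt S)(1+S)$. Since $g^{l\bar m}S_lS_{\bar m}\leq2S\sum|\nabla U|^2$, this implies
\[
\cP\sqrt{1+S}\geq-C(1+\tau+\sqrt S)\sqrt{1+S}.
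\]
For large $K$, at a maximum of $\sqrt{1+S}+K|\mu|^2$ we then have $S\leq C(1+\tau)\sqrt{1+S}$. Therefore
\begin{equation}\label{S}
\sqrt S\leq C(1+\sup\tau).
\end{equation}

\textbf{Step 5.} Put $m=\max(1,\sup\varphi)$. We have $|d\mu|_\omega^2\leq CS\tr_\omega h$. So \eqref{tau} and \eqref{S} bound $\tr_\omega h$ and $|d\mu|_\omega$ by $e^{Cm}$. By \eqref{cs} and Proposition~\ref{minus},
\[
F(w,I_-w)=g(w,w)\leq e^{Cm}\,y^*\omega(w,I_-w).
\]
The same proposition, with Step 2 and \eqref{volume}, gives $\eta(w)^2\leq CF(w,I_-w)$ and $\int e^\psi y^*\omega^n\leq C$. We may therefore apply Lemma~\ref{sup} to $(y^{-1})^*F$, with $B=C$ and $R=e^{Cm}$. Since $|\psi-\varphi|\leq C$, the result is
\[
m\leq C+C\sqrt m.
\]
Hence $m\leq C$. It follows that $\varphi$ and $|d\mu|_\omega$ are bounded and that $h$ is uniformly equivalent to $\omega$.

\textbf{Step 6.} The operator $\cP$ is now uniformly elliptic with bounded coefficients, and $\cP\varphi$ is bounded. By the Krylov--Safonov theorem, $\varphi$ has a uniform H\"older bound, and so does $\log\det k=-\Psi-\varphi$. By \eqref{Qk}, $\cP(k^{p\bar q}\xi_p\bar\xi_q)\geq-C$ for every constant unit covector $\xi$. The Evans--Krylov oscillation argument \cite[\S17.4]{GT} uses only these two facts and the concavity of $\log\det$, and not that the matrix is a Hessian. It bounds $k$ in $C^\gamma$ for some $\gamma\in(0,1)$.

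By \eqref{Qk}, $|\Delta k|\leq C(1+|dk|_\omega^2)$ in a fixed finite atlas. The coefficients of $\Delta$ are smooth functions of $(z,k)$. Choose $\gamma'\in(1-\gamma,1)$. The $L^p$ estimates and interpolation give
\[
\|k\|_{C^{1,\gamma'}}\leq C(1+\|k\|_{C^1}^2)\leq C(1+\|k\|_{C^{1,\gamma'}}^{2\vartheta}),\qquad\vartheta=\frac{1-\gamma}{1+\gamma'-\gamma}<\frac12.
\]
So $k$ is bounded in $C^{1,\gamma'}$. The right side of \eqref{Qk} is a smooth function of $(z,k,\mu,d\mu)$. Schauder estimates, applied alternately to \eqref{Pmu} and \eqref{Qk}, therefore bound all derivatives of $\mu$ and $k$. Finally, $\varphi$ is given by \eqref{MA}, and $\alpha$ by the $(1,0)$-part of $d\varphi=\lambda+\bar\lambda$.
\end{proof}

\section{The global generalized K\"ahler potential}\label{s4}

We now replace $c$ by $tc$ and let $t\in\R$ vary. Let $\mathcal M$ be the space of tuples $(t,\kappa,\alpha,\varphi)$ such that $(\alpha,\varphi)$ is a positive Legendrian section for $tc$ and $\omega_\kappa$. Equation \eqref{MA} defines a continuous map
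\[
\Pi:\mathcal M\to\R\times\cK\times C^\infty(X,\R),\qquad(t,\kappa,\alpha,\varphi)\mapsto(t,\kappa,f).
\]
It is proper by Theorem~\ref{estimates}, since the two-sided bound on $h$ ensures that limits remain positive. It remains to show that $\Pi$ is locally invertible and to count its sheets.

\subsection{Hamiltonian deformations}

\begin{lemma}\label{variation}
Let $(\dot\alpha,\dot\varphi)$ be a variation through Legendrian sections, with $c$ and $\kappa$ fixed. Let $u=\dot\varphi-\Re(c^{ab}\mu_a\dot\mu_b)$ be the value of the contact form on it. Then
\[
\dot F=i\del_-\dbar_-u,\qquad\dot\Phi=\cL u,\qquad\dot\mu_a=-\del_-u(H_{\mu_a}).
\]
\end{lemma}
\begin{proof}
Put $\gamma=\dot\alpha+c^{ab}\dot\mu_a\,d\mu_b$. Then $\dot\lambda=\gamma+d(\frac12c^{ab}\mu_a\dot\mu_b)$, so $\gamma+\bar\gamma=du$. Since $\dot\mu_a=\dot\alpha(Z_a)$,
\[
\gamma(D^p)=c^{ab}Z_a^p\dot\mu_b+c^{ab}\dot\mu_aZ_b^p=0.
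\]
Hence $\gamma=\del_-u$ and $\dot F=-i\,d\gamma=i\del_-\dbar_-u$. Evaluating $\gamma$ on $H_{\mu_a}$ gives $-\dot\mu_a$. Finally $\dot k^{p\bar q}=-i\dot F(D^p,\bar D^q)$, so that $\dot\Phi=-h_{p\bar q}\dot k^{p\bar q}=\cL u$.
\end{proof}

\begin{proposition}\label{open}
The map $\Pi$ is a local homeomorphism, and its local inverses take smooth paths to smooth paths.
\end{proposition}
\begin{proof}
Fix a point of $\mathcal M$. The contact forms on $\cZ\times\R$ depend smoothly on $(t,\kappa)$. We use the Legendrian neighbourhood theorem, together with Gray's stability argument near a compact set \cite[Chapter 2]{Ge}. For nearby $(t,\kappa)$ they give a smooth family of contact embeddings into $\cZ\times\R$ of a neighbourhood of the zero section of $J^1M$. At the initial parameter, the zero section maps to the given section. Nearby Legendrian sections are then the images of the 1-jets of small functions $u_1$ on $M$.

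The metric $h$ at a point of a Legendrian section depends only on that point and the tangent plane there. So \eqref{MA}, in the form $\Phi-\varphi-\Psi=0$, is a scalar second order equation for $u_1$. Its left side is a $C^1$ function of $(t,\kappa)$, of $f\in C^3$ and of $u_1\in C^{2,\gamma}$, with values in $C^\gamma$.

At a solution, the linearization is unaffected by reparametrizing the section, so we may compute it at fixed points of $X$. The function $u$ of Lemma~\ref{variation} is a nowhere vanishing multiple of $\dot u_1$. By that lemma, the linearization in $u_1$ is
\[
u\longmapsto\cL u+\Re\big(tc^{ab}\mu_a\,\del_-u(H_{\mu_b})\big)-u.
\]
This is a real elliptic operator whose zeroth order coefficient is $-1$. It is therefore an isomorphism $C^{2,\gamma}\to C^\gamma$, and the implicit function theorem gives a locally unique solution for nearby data. For smooth $f$ the solution is smooth, by elliptic regularity. The local inverse is continuous in the $C^\infty$ topology because $\Pi$ is proper. The same argument in $C^{j,\gamma}$, for every $j$, gives smooth dependence on finitely many parameters.
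\end{proof}

\subsection{The space of generalized K\"ahler structures}

\begin{theorem}\label{main}
Let $X$ be a connected compact K\"ahler manifold and $\sigma$ an abelian Poisson structure on it. For every K\"ahler class $\kappa$ and every $f\in C^\infty(X,\R)$, equation \eqref{MA} has exactly one solution among positive Legendrian sections. The map \eqref{map} is a homeomorphism
\[
\GK(X,\sigma)\cong\cK\times C^\infty(X,\R)/\R.
\]
\end{theorem}
\begin{proof}
The map $\Pi$ is a proper local homeomorphism between metrizable spaces, and its target is connected. So all of its fibres have the same finite cardinality. For $t=0$ we have $\alpha=\del\varphi$, and \eqref{MA} becomes
\[
(\omega+i\del\dbar\varphi)^n=e^{\varphi+f}\omega^n,\qquad\omega+i\del\dbar\varphi>0.
\]
When $f=0$, the maximum principle shows that $\varphi=0$ is the only solution. Hence $\Pi$ is a homeomorphism. Adding a constant to $\varphi$ subtracts it from $f$. The theorem follows by restricting to $t=1$ and applying Proposition~\ref{leg}.
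\end{proof}

Recall from \cite{GiS,AFSU,ASU} that, in symplectic type, a \emph{canonical deformation} is a smooth path of structures for which $\dot F$ is closed and of type $(1,1)$ for $I_-$. It is \emph{Hamiltonian} if $\dot F=i\del_-\dbar_-u$ for a path of real functions $u$. Since $\dot\sigma^{pl}=i\dot F(D^p,D^l)$, the canonical deformations are exactly the smooth paths with $\sigma$ fixed.

\begin{corollary}\label{cor}
Let $\sigma$ be an abelian Poisson structure on a connected compact K\"ahler manifold $X$.
\begin{enumerate}
\item The space $\GK(X,\sigma)$ is a single class under canonical deformation, and it is contractible.
\item The structures in any given K\"ahler class form a nonempty contractible space, and any two of them are joined by a Hamiltonian deformation.
\item Every $F\in\GK(X,\sigma)$ is the member $F_1$ of a smooth family of cohomologous structures $F_t\in\GK(X,t\sigma)$, $t\in\R$, with $F_0$ K\"ahler. The map $F\mapsto F_0$ is a homeomorphism onto the space of K\"ahler forms on $X$.
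\item For every $F\in\GK(X,\sigma)$, the complex manifolds $(M,I_+)$ and $(M,I_-)$ are isomorphic.
\end{enumerate}
\end{corollary}
\begin{proof}
The target of \eqref{map} is convex, and its line segments lift to smooth paths by Proposition~\ref{open}. This gives (1) and, with Lemma~\ref{variation}, also (2). For (3), vary $t$ while holding $(\kappa,f)$ fixed. Statement (4) is part of Proposition~\ref{minus}.
\end{proof}

\begin{remark}\label{limits}
The abelian hypothesis provides the global model $\cZ$, and with it the action $\varphi$. It also provides the function $|\mu|^2$, whose Laplacian controls $|d\mu|^2$ with no curvature error. For a general Poisson structure we know no substitute for either. The term $\varphi$ in \eqref{MA} is responsible for the term $\mu_a$ in \eqref{Pmu}, and so for the bound in Step 1. Without it we do not know how to bound the moment map.
\end{remark}

\end{document}
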